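\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\norm}[1]{\|#1\|}

\title{A Simpler Proof of the Forbes--Kelley Theorem\\ on Read-Once Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pseudorandom generators for read-once branching programs (roBPs) are a basic tool for derandomizing small-space computation. Nisan's generator fools polynomial-width roBPs with seed-length $O(\log^2 n)$, but it relies on the order in which its output is read.

Forbes and Kelley~\cite{fk18} achieved seed-length $O(\log^3 n)$ for all orders at once. Their analysis rests on a decomposition of the program's Fourier expansion, which sorts the terms by the step at which they reach degree $k$.

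We prove their theorem, with the same parameters, without any such decomposition. We approximate the acceptance probability of each node by a low-degree polynomial, and note that the discrepancy between a node and its successors is both small and of low degree. The only Fourier-analytic input is Parseval's identity for an arbitrary bounded function. The argument also recovers their constant-width result, and it covers programs that choose their order adaptively.
\end{abstract}

\section{Introduction}

Removing randomness from efficient algorithms is one of the main aims of complexity theory, and pseudorandom generators (PRGs) are the standard means. A map $G:\{0,1\}^\ell\to\pmo^n$ \emph{$\eps$-fools} a function $f$ if
\[
  \Big|\,\E_{z\in\{0,1\}^\ell} f(G(z))-\E_{x\in\pmo^n} f(x)\,\Big|\le\eps\;,
\]
and one wants the seed-length $\ell$ to be small. For logspace algorithms the functions to be fooled are roBPs of polynomial width. Such a program reads $x_1,\dots,x_n$ in turn and is in one of $w=\poly(n)$ states after each step.

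Nisan~\cite{n92} fooled these programs with $\ell=O(\log^2 n)$. His analysis, like that of Impagliazzo, Nisan and Wigderson~\cite{inw94}, cuts the input into a first and a second half, and so depends on the reading order. Tzur~\cite{t09} showed that Nisan's generator can indeed fail when the order is changed. This leads to the class of \emph{unknown-order} roBPs, which read $x_{\pi(1)},\dots,x_{\pi(n)}$ for a permutation $\pi$ that the generator is not told.

For this class, Bogdanov, Papakonstantinou and Wan~\cite{bpw11} obtained seed-length $(1-\Omega(1))n$, and Impagliazzo, Meka and Zuckerman~\cite{imz12} obtained $(nw)^{1/2+o(1)}$. Building on the ``bounded independence plus noise'' method of Haramaty, Lee and Viola~\cite{hlv17}, Forbes and Kelley~\cite{fk18} reached $O(\log^3 n)$. Their proof is presented in the survey of Hatami and Hoza~\cite{hh23}, and Chen, Lyu, Tal and Wu~\cite{cltw23} extended it to programs whose order depends on the input. All the proofs we know of go through a version of the Fourier decomposition in~\cite{fk18}.

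\section{Our Work}

We give a simpler proof of the following theorem. Throughout, $n\ge4$, $0<\eps\le 1/2$, and logarithms are in base $2$.

\begin{theorem}[Forbes and Kelley~\cite{fk18}]\label{main1}
There is an explicit PRG with seed-length $O(\log(nw/\eps)\cdot\log^2 n)$ that $\eps$-fools all unknown-order roBPs of width $w$. In particular, seed-length $O(\log^3 n)$ suffices for width $\poly(n)$ and error $1/\poly(n)$.
\end{theorem}

The proof never refers to layers or to a variable order, so it applies as written to the adaptive programs of~\cite{cltw23}. It uses no outside result except the standard construction of $k$-wise independent bits.

\subsection{Our Techniques}

The generator is that of Forbes and Kelley, up to minor changes. It follows the iterated restriction method of Ajtai and Wigderson~\cite{aw89} and of Gopalan et al.~\cite{gmrtv12}: each of $O(\log n)$ rounds assigns about half of the remaining variables using bounded independence. The difficulty is to show that one round nearly preserves the acceptance probability.

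Forbes and Kelley do this in three steps. They first prove an identity that writes the high-degree part of the program as a sum of $n$ products, each of a homogeneous piece of a prefix with the corresponding suffix. They then compute the second moment of a homogeneous piece under bounded independence plus noise. Finally, they factor the noise across each cut to discard the suffixes \cite[Proposition 6.1, Lemmas 6.2 and 6.3]{fk18}.

We replace these steps by one observation (Lemma~\ref{transfer}): \emph{if the function computed at every node of a branching program is close in mean square to a low-degree polynomial, then bounded independence fools the program.} Its proof uses only the triangle inequality and Cauchy--Schwarz, and it does not matter what the polynomials are. Under noise, every bounded function has such an approximation. So the structure of the program and the Fourier expansion are used in separate places, and one never has to be matched against the other.

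Several ingredients have precedents. Bazzi~\cite{b09} and Razborov~\cite{r09} used mean-square approximations of subformulas to fool DNFs. Cheng and Hoza~\cite{ch20} certified numerical estimates of probabilities in an roBP by checking their local consistency; we do this with polynomials in place of numbers. We treat a partial assignment as a point of $[-1,1]^n$, following Chattopadhyay, Hatami, Hosseini and Lovett~\cite{chhl18}. Finally, if one does compute our discrepancies for Fourier truncations, they turn out to be the suffix analogues of the homogeneous pieces in~\cite{fk18}. The simplification is that they need not be computed.

\subsection{The Constant-Width Case}

For small width, Forbes and Kelley shortened the seed using a Fourier bound of Chattopadhyay, Hatami, Reingold and Tal~\cite{chrt18}, which followed work of Reingold, Steinke, Vadhan and Wan~\cite{rsv13,svw14}. Given the same bound, our argument yields the same result.

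\begin{theorem}[Forbes and Kelley~\cite{fk18}]\label{main2}
There is an explicit PRG with seed-length $O(w\cdot\log(nw/\eps)\cdot\log n\cdot\log\log n)$ that $\eps$-fools all unknown-order roBPs of width $w$.
\end{theorem}

\subsection{Beyond Read-Once Programs}

Unlike the decomposition it replaces, Lemma~\ref{transfer} does not need the program to be read-once. As an illustration, it derives Braverman's theorem~\cite{b10} directly from Tal's Fourier tail bound~\cite{t17}.

\begin{theorem}\label{ac0}
Fix $d\ge2$. Every depth-$d$ AND/OR circuit with $m\ge2$ wires, whose inputs are literals, is $\eps$-fooled by $O(\log^{d-1}m\cdot\log(m/\eps))$-wise independent bits.
\end{theorem}

For general $d$, the best earlier bound we know of is $(\log m)^{3d+O(1)}\log(1/\eps)$, due to Harsha and Srinivasan~\cite{hs16}. Nothing else in this paper depends on Theorem~\ref{ac0}.

\section{Preliminaries}

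A \emph{branching program} is a directed acyclic graph with a start node $o$. Each sink is labeled $0$ or $1$. Every other node $v$ reads some variable $x_i\in\pmo$ and has two successors $v^+$ and $v^-$, possibly equal. The computation moves to $v^+$ or $v^-$ according to the sign of $x_i$, and it outputs the label of the sink it reaches. The \emph{size} is the number of non-sink nodes, and size bounds $s$ are taken to be at least $1$. The program is \emph{read-once} if no directed path reads a variable twice. An unknown-order roBP of width $w$ is thus a read-once program of size at most $nw$.

We attach a real polynomial $f_v(y_1,\dots,y_n)$ to each node. At a sink it is the label, and at a node that reads $x_i$ it is
\begin{equation}\label{rec}
  f_v=\frac{1+y_i}{2}\,f_{v^+}+\frac{1-y_i}{2}\,f_{v^-}\;.
\end{equation}
On $\pmo^n$, $f_v$ is the output of the program started at $v$. On $[-1,1]^n$ the two weights in \eqref{rec} are nonnegative and sum to $1$, so $f_v$ takes values in $[0,1]$. If the program is read-once, then $f_{v^+}$ and $f_{v^-}$ do not involve $y_i$, so every $f_v$ is multilinear. We call $f=f_o$ the \emph{polynomial of the program}.

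\subsection{Fourier Analysis}

Write a multilinear polynomial as $g(y)=\sum_{S\subseteq[n]}\widehat g(S)\prod_{i\in S}y_i$. If $X$ has independent coordinates of mean $0$ and variance $\sigma^2$, then distinct monomials in $X$ are orthogonal, and so
\begin{equation}\label{parseval}
  \E\, g(X)=g(0)\;,\qquad \E\, g(X)^2=\sum_S\sigma^{2|S|}\,\widehat g(S)^2\;.
\end{equation}
We use two such distributions. The first is the uniform string $U\in\pmo^n$, for which $\sigma^2=1$ and \eqref{parseval} is Parseval's identity. The second is the string $Z$ whose independent coordinates equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$, for which $\sigma^2=\frac12$.

The next theorem is needed only for Theorem~\ref{main2}.

\begin{theorem}[\cite{chrt18}]\label{chrt}
There is a constant $C\ge2$ such that, if $g$ is the polynomial of a width-$w$ roBP reading at most $n$ variables in a fixed order, then $\sum_{|S|=j}|\widehat g(S)|\le(C\log n)^{wj}$ for every $j\ge 0$.
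\end{theorem}

\subsection{Pseudorandom Primitives}

A random string in $\pmo^N$ is \emph{$k$-wise independent} if every set of at most $k$ coordinates is uniformly distributed. It can be sampled from $O(k\log N)$ bits by evaluating a random polynomial of degree less than $k$ over a field of size $2^{\lceil\log N\rceil}$ (see~\cite{hh23}).

The string is \emph{$\gamma$-almost $k$-wise independent} if every such set is within total variation distance $\gamma$ of uniform. This can be achieved explicitly with $O(k+\log\log N+\log(1/\gamma))$ bits~\cite{nn93,aghp92}.

\section{The Generator}

We regard $y\in\{-1,0,1\}^n$ as a partial assignment in which $0$ means ``unassigned''. Let $y\circ z$ be the result of filling the zeros of $y$ from $z$. That is, $(y\circ z)_i$ equals $y_i$ if $y_i\ne0$ and equals $z_i$ otherwise.

Let $(a,b)\in\pmo^{n}\times\pmo^n$ be a $4k$-wise independent string of length $2n$, and put $Y=(a+b)/2$. Any $2k$ coordinates of $Y$ are distributed as in $Z$. Take independent copies $Y^{(1)},\dots,Y^{(r)}$ of $Y$ and, independently of them, a $k$-wise independent $D\in\pmo^n$. The output of the generator is
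\[
  G=Y^{(1)}\circ Y^{(2)}\circ\cdots\circ Y^{(r)}\circ D\in\pmo^n\;.
\]

\begin{lemma}\label{mainlem1}
Let $r=\lceil\log n\rceil+1$ and $k\ge1$. Then $G$ fools every read-once program of size at most $s$ with error at most $5rs\cdot2^{-k/2}$.
\end{lemma}

Theorem~\ref{main1} follows by taking $s=nw$ and $k=\lceil2\log(5rs/\eps)\rceil$. The seed-length is $O(rk\log n)=O(\log(nw/\eps)\log^2n)$, and computing $G$ amounts to evaluating $r+1$ polynomials over small fields.

For small width, define $G^*$ in the same way, except that $(a,b)$ is only $\gamma$-almost $4k$-wise independent, where
\[
  \gamma=2^{-k}/L^2\;,\qquad L=(C\log n)^{wk}\;.
\]

\begin{lemma}\label{mainlem2}
Let $r=2\lceil\log n\rceil+2$ and $k\ge2$. Then $G^*$ fools every unknown-order roBP of width $w$ with error at most $10rnw\cdot2^{-k/2}$.
\end{lemma}

Theorem~\ref{main2} follows by taking $k=\lceil2\log(10rnw/\eps)\rceil$. Each of the $r$ rounds costs $O(wk\log\log n)$ bits, and $D$ costs $O(k\log n)$ bits.

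\section{Proof Strategy}

By \eqref{parseval}, the acceptance probability of a read-once program is $\E f(U)=f(0)=\E f(Z)$. To analyze one round we therefore compare $\E f(Y)$ with $\E f(Z)$. Polynomials of low degree have the same expectation under $Y$ and $Z$, and $f(Z)$ is close to $q(Z)$ for a low-degree $q$. The obstacle is that the error $f-q$ has high degree, so its being small under $Z$ says nothing directly about $Y$.

To get around this, we approximate every $f_v$ by some $q_v$ and ask by how much the $q_v$ violate the recurrence \eqref{rec}. The violation is small under $Z$, because the $f_v$ obey the recurrence exactly. It has low degree, because it involves only the $q_v$. Hence it is small under $Y$ as well. Since \eqref{rec} merely takes averages, an approximate solution is close to the exact one.

\section{Proof of Lemma~\ref{mainlem1}}

We begin with the main observation. Here the program need not be read-once.

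\begin{lemma}\label{transfer}
Let $X,Y$ be random vectors in $[-1,1]^n$ such that $\E\,p(Y)=\E\,p(X)$ for all polynomials $p$ of degree at most $2k$, and write $\norm{p}=(\E\,p(X)^2)^{1/2}$. Suppose that each node $v$ of a branching program of size at most $s$ has a polynomial $q_v$ of degree less than $k$ with $\norm{f_v-q_v}\le\delta$. Then
\[
  |\E f(Y)-\E f(X)|\le4s\delta\;.
\]
\end{lemma}

\begin{proof}
We may take $q_v=f_v$ at the sinks. Put $e_v=f_v-q_v$, and for each node $v$ that reads a variable $x_i$ put
\[
  R_v=e_v-\frac{1+y_i}{2}\,e_{v^+}-\frac{1-y_i}{2}\,e_{v^-}\;.
\]
The weights lie in $[0,1]$, so $\norm{R_v}\le3\delta$. By \eqref{rec} the terms $f_v,f_{v^+},f_{v^-}$ cancel, so $R_v$ has degree at most $k$. Hence
\[
  \E|R_v(Y)|\le\big(\E\,R_v(Y)^2\big)^{1/2}=\norm{R_v}\le3\delta\;.
\]

At any point $y\in[-1,1]^n$ the weights sum to $1$, so $|e_v|\le|R_v|+\max(|e_{v^+}|,|e_{v^-}|)$. Start at $o$ and keep moving to a successor that attains the maximum. This path repeats no node and ends at a sink, where the error is $0$. Thus $|e_o(y)|\le\sum_v|R_v(y)|$, and
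\[
  |\E f(Y)-\E f(X)|\le\E|e_o(Y)|+|\E\,q_o(Y)-\E\,q_o(X)|+\E|e_o(X)|\le3s\delta+0+\delta\;.\qedhere
\]
\end{proof}

Now let $Y$ again denote the string used in the generator.

\begin{lemma}\label{round}
If $f$ is the polynomial of a read-once program of size at most $s$, then $|\E f(Y)-f(0)|\le4s\cdot2^{-k/2}$.
\end{lemma}

\begin{proof}
Let $q_v$ consist of the terms of $f_v$ of degree less than $k$. Using \eqref{parseval} for $Z$ and then for $U$,
\[
  \E\,(f_v-q_v)(Z)^2=\sum_{|S|\ge k}2^{-|S|}\widehat{f_v}(S)^2\le2^{-k}\,\E f_v(U)^2\le2^{-k}\;.
\]
A monomial of degree at most $2k$ involves at most $2k$ coordinates, so it has the same expectation under $Y$ and $Z$. Apply Lemma~\ref{transfer} with $X=Z$ and $\delta=2^{-k/2}$, and recall that $\E f(Z)=f(0)$.
\end{proof}

\subsection{Iterating the Rounds}\label{iterate}

\begin{proof}[Proof of Lemma~\ref{mainlem1}]
Let $W_0=0$ and $W_t=W_{t-1}\circ Y^{(t)}$, so that $f(W_0)=\E f(U)$ and $G=W_r\circ D$.

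For a fixed $y\in\{-1,0,1\}^n$, the map $z\mapsto f(y\circ z)$ is the polynomial of a read-once program of the same size: at each node that reads an assigned variable, point both edges to the successor selected by $y$. Its value at $z=0$ is $f(y)$. Conditioning on $W_{t-1}$ and applying Lemma~\ref{round} therefore gives
\[
  |\E f(W_t)-\E f(W_{t-1})|\le4s\cdot2^{-k/2}\qquad(1\le t\le r)\;.
\]

If $W_r$ has fewer than $k$ zeros, then $z\mapsto f(W_r\circ z)$ is multilinear in fewer than $k$ variables, and so $\E_D f(W_r\circ D)=f(W_r)$. In any case both sides lie in $[0,1]$. A given set of $k$ coordinates is zero in all $r$ rounds with probability $2^{-kr}$, so
\[
  |\E f(G)-\E f(W_r)|\le\Pr[W_r\text{ has at least $k$ zeros}]\le n^k2^{-kr}\le2^{-k}\;.
\]
The total error is at most $4rs\cdot2^{-k/2}+2^{-k}\le5rs\cdot2^{-k/2}$.
\end{proof}

This completes the proof of Theorem~\ref{main1}.

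\section{Proof of Lemma~\ref{mainlem2}}

\begin{proof}
Let $Y=(a+b)/2$ be the string used in $G^*$, and put $s=nw$ and $\delta=2^{-k/2}$. Write $|p|_1$ for the sum of the absolute values of the coefficients of $p$, and note that $|pp'|_1\le|p|_1|p'|_1$. Comparing one monomial at a time gives
\[
  |\E\,p(Y)-\E\,p(Z)|\le2\gamma|p|_1\qquad\text{whenever }\deg p\le2k\;.
\]
Choose $q_v$ as in Lemma~\ref{round}. Each $f_v$ is itself the polynomial of a width-$w$ roBP, so Theorem~\ref{chrt} gives $|q_v|_1\le\sum_{j<k}(C\log n)^{wj}\le L$. Since $R_v=\frac{1+y_i}{2}q_{v^+}+\frac{1-y_i}{2}q_{v^-}-q_v$, we get $|R_v|_1\le3L$.

The proof of Lemma~\ref{transfer} compared the two distributions only on the polynomials $R_v^2$ and $q_o$. For these we now have
\[
  \E\,R_v(Y)^2\le9\delta^2+18\gamma L^2=27\delta^2\le(6\delta)^2\;,\qquad|\E\,q_o(Y)-\E\,q_o(Z)|\le2\gamma L\le2\delta\;.
\]
That proof therefore yields $|\E f(Y)-f(0)|\le6s\delta+2\delta+\delta\le9s\delta$.

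Redirecting edges as in Section~\ref{iterate} preserves the width and the reading order, so this bound holds in each of the $r$ rounds. A given set of $k$ coordinates of $Y$ is zero with probability at most $2^{-k}+\gamma\le2^{1-k}\le2^{-k/2}$. The last step thus contributes error at most $n^k2^{-kr/2}\le2^{-k}$, and the total is at most $10rs\delta$.
\end{proof}

\section{Proof of Theorem~\ref{ac0}}

We use the following theorem of Tal~\cite{t17}, which sharpens that of Linial, Mansour and Nisan~\cite{lmn93}. For each $d\ge2$ there is a constant $c$ such that, if $g:\pmo^n\to\{0,1\}$ has a depth-$d$ AND/OR circuit with at most $M\ge2$ gates, then
\[
  \sum_{|S|\ge k}\widehat g(S)^2\le2\cdot2^{-k/(c\log M)^{d-1}}\qquad\text{for all }k\ge1\;.
\]

\begin{proof}
Unfold the circuit into a depth-$d$ formula with at most $s=m^d$ leaves and at most $ds$ gates. Evaluate the formula from left to right, skipping the remaining children of a gate as soon as its value is known. When the evaluation arrives at a leaf $v$, every left sibling of $v$ or of an ancestor of $v$ has taken the neutral value of its parent ($1$ for AND, $0$ for OR). The next leaf to be read, or else the output, is therefore determined by $v$ and the bit read there. So this evaluation is a branching program with one non-sink node per leaf.

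On $\pmo^n$, $f_v$ is computed by the formula with all those left siblings deleted, which again has depth at most $d$ and at most $ds$ gates. Let $q_v$ be the part of degree less than $k$ in the Fourier expansion of this Boolean function. By Tal's theorem, some $k=O(\log^{d-1}m\cdot\log(m/\eps))$ ensures that $\E\,(f_v-q_v)(U)^2\le(\eps/4s)^2$ for every $v$. Now apply Lemma~\ref{transfer} with $X=U$ and with $Y$ any $2k$-wise independent string.
\end{proof}

\end{document}
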